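\documentclass[10pt,a4paper,envcountsame]{llncs}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{paralist}
\usepackage{hyperref}

\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\trans}[1]{\xrightarrow{#1}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\obs}{\operatorname{obs}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\last}{\operatorname{last}}
\newcommand{\fl}{\operatorname{fl}}
\newcommand{\crs}{\operatorname{cr}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\stab}[1]{\langle #1\rangle}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}

\title{Equivalence Problem for Unambiguous Pushdown Automata with Bounded Nondeterminism}
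\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Equivalence for Unambiguous PDA with Bounded Nondeterminism}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
S\'enizergues proved that equivalence of deterministic pushdown automata is decidable, and it is a long-standing question whether determinism can be relaxed to unambiguity. We show that it can for automata that make a bounded number of nondeterministic choices. Thus equivalence is decidable for finite disjoint unions of deterministic context-free languages, whereas without disjointness even universality of a union of two such languages is undecidable. More generally, we show that every linear identity between characteristic functions of deterministic context-free languages can be decided: over any field, a false identity fails on a word of primitive recursive length. The stacks of the automata need not be synchronized in any way. The proof does not use S\'enizergues' theorem, which is the case of two languages.
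\end{abstract}

\section{Introduction}

An automaton is \emph{unambiguous} if no word has two accepting runs. The language of such an automaton is described by the function that counts its accepting runs, so comparing two languages amounts to testing a linear identity. For finite automata this puts equivalence in polynomial time~\cite{SH85}; see~\cite{Col15} for a survey. Unambiguity helps for infinite-state systems as well. Czerwi\'nski, Figueira and Hofman~\cite{CFH20} showed that it lowers the complexity of universality for vector addition systems with states from Ackermannian to exponential space, and Czerwi\'nski and Hofman~\cite{CH25} showed that it makes their equivalence decidable.

The closing discussion of~\cite{CFH20} asks the same question about pushdown automata (PDA). For deterministic ones (DPDA), equivalence was posed by Ginsburg and Greibach~\cite{GG66} and proved decidable three decades later by S\'enizergues~\cite{Sen01}. Stirling~\cite{Sti02} gave a primitive recursive bound, and Jan\v{c}ar~\cite{Jan10,Jan14} recast both results in terms of first-order grammars. For unambiguous PDA the problem is open. So is its quantitative version, multiplicity equivalence of context-free grammars, which is interreducible with language equivalence of probabilistic PDA~\cite{FJKW14}.

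Several special cases are known. Equality of an unambiguous context-free language and a regular language can be decided by counting words of each length~\cite{SS78,Cle20}. Commutative generating functions also handle certain bounded languages~\cite{BCNSW23}. Linear algebra handles weighted automata whose runs on a given word all have the same stack height, such as visibly pushdown automata~\cite{KMOWW13} and one-counter automata with a deterministic counter~\cite{MPSS23}. None of these results covers a PDA that makes a single guess and then behaves like one of two arbitrary DPDA.

This case shows an obstacle to extending the proofs for DPDA. They rely on \emph{balancing}: if two configurations are equivalent, then the deep part of one can be replaced by pieces of the other, so that only one stack needs to be followed. In an identity $L_1+L_2=L_3+L_4$, the same replacement turns one run into three, and repeating it increases the number of runs without bound. Nor can the summands be matched in pairs. For instance, for $P=\{a^nb^n \mid n\geq1\}$ and $R=\{a^nb^{2n} \mid n\geq1\}$ we have
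\[
 (cP\cup dP)\uplus(cR\cup dR)=(cP\cup dR)\uplus(cR\cup dP).
\]
The four summands are deterministic and pairwise different, and their sum is not deterministic.

\paragraph*{Our contribution}
We prove that all linear identities between deterministic context-free languages are decidable. Consequently, equivalence is decidable for unambiguous PDA with \emph{bounded nondeterminism}, in which the number of guesses in an accepting run is bounded by a constant. PDA with bounded nondeterminism accept exactly the finite unions of deterministic context-free languages. Herzog~\cite{Her97} showed that the amount of nondeterminism gives a strict hierarchy, with non-recursive gains in succinctness at each level, even for unambiguous automata. S\'enizergues' theorem concerns the first level of this hierarchy, and we cover all its finite levels. To our knowledge, it was not known how to decide even whether three deterministic context-free languages partition $\Sigma^*$. We do not settle the problem for unambiguous PDA with unbounded nondeterminism.

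We replace balancing by two arguments. The first applies to arbitrary context-free grammars. It says that if the shortest counterexamples to a linear identity are long, then they cannot be described by a small number of states, even locally. The second uses Gaussian elimination over a skew field to isolate each deterministic run from the others. Embedding noncommutative series in a skew field is an idea of Harju and Karhum\"aki~\cite{HK91}. To an isolated run we apply a linear-algebraic version of Stirling's extension theorem~\cite{Sti02}; see also the subwords lemma of~\cite{Sen03} and the presentation through recurring patterns in~\cite{Jan14}.

\section{Preliminaries}

We write $\Sigma$ for a finite alphabet, $\eps$ for the empty word, and $\Sigma^{\leq D}$ for the set of words of length at most $D$.

A PDA has one initial configuration, may have $\eps$-transitions, and accepts by final states. Two different transitions \emph{conflict} if they have the same source state and top stack symbol, and either they read the same letter or at least one of them reads $\eps$. A \emph{guess} is a transition that conflicts with another one. A DPDA is a PDA without guesses. A PDA has \emph{bounded nondeterminism} if there is a constant that bounds the number of occurrences of guesses in every accepting run. Two PDA are \emph{multiplicity equivalent} if every word has the same number of accepting runs in both. For this last notion we assume that no $\eps$-transition leaves a final state, so that an accepting run cannot be prolonged to another one on the same word.

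For a field $\K$, we denote by $\K\langle\!\langle\Sigma^*\rangle\!\rangle$ the ring of formal series $f=\sum_w f[w]\,w$, with the product induced by concatenation. The \emph{quotient} $u^{-1}f$ is given by $(u^{-1}f)[w]=f[uw]$. The \emph{order} $\ord f$ is the least length of a word with a nonzero coefficient, and $\ord 0=\infty$. The characteristic series of a language $L$ is $\chi_L$. Series over the monoid $\Sigma^*\times\Sigma^*$ are defined in the same way, the length of $(u,v)$ being $|u|+|v|$.

A \emph{valued skew field} is a division ring $\F$ with a map $\nu\colon\F\to\Z\cup\{\infty\}$ such that $\nu(x)=\infty$ only for $x=0$, and
\[
 \nu(0)=\infty,\qquad \nu(xy)=\nu(x)+\nu(y),\qquad \nu(x+y)\geq\min(\nu(x),\nu(y)).
\]
The valuation of a vector or a matrix is the least valuation of its entries. A matrix $M$ is \emph{integral} if $\nu(M)\geq0$, in which case $\nu(Mx)\geq\nu(x)$ for every vector $x$. We often use that $\nu(y)>\nu(x)$ implies $\nu(x+y)=\nu(x)$, for scalars and for vectors. Column vectors form a vector space with scalars acting on the right.

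\begin{proposition}[Mal'cev and Neumann, see~\cite{Neu49,Lam01}]\label{prop:mn}
Let $\mathcal M$ be $\Sigma^*$ or $\Sigma^*\times\Sigma^*$. The ring $\K\langle\!\langle\mathcal M\rangle\!\rangle$ embeds in a valued skew field in which $\K$ is central and whose valuation extends $\ord$.
\end{proposition}
\begin{proof}
The monoid $\mathcal M$ generates a free group or a product of two free groups. This group has a total order invariant under multiplication on both sides. Length extends to a homomorphism from the group to $\Z$, and comparing first by length gives another invariant order. By the Mal'cev--Neumann theorem, the series over the group with well-ordered support form a skew field. It contains $\K\langle\!\langle\mathcal M\rangle\!\rangle$, because $\mathcal M$ has finitely many elements of each length. Let $\nu$ be the length of the least element of the support.
\qed\end{proof}

We also recall a standard normal form~\cite{Har78,Sti02,Jan10}. A \emph{normal DPDA} has states $Q$ and stack symbols $\Gamma$, and each pair $pX\in Q\times\Gamma$ is of one of two kinds. An \emph{unstable} pair has a single rule $pX\trans{\eps}q$. A \emph{stable} pair has, for each $a\in\Sigma$, at most one rule $pX\trans{a}q\alpha$, where $\alpha\in\Gamma^{\leq2}$. The top of the stack is on the left.

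\begin{lemma}[see~\cite{Har78,Sti02,Jan10}]\label{lem:normal}
Given a DPDA accepting $L$ and a fresh letter $\$$, one can construct a normal DPDA accepting $L\$$ by empty stack, and an unambiguous grammar in Chomsky normal form generating $L\$$. Both constructions are primitive recursive.
\end{lemma}

In a normal DPDA, let $[p\alpha q]$ be the characteristic series of the words that lead from $p\alpha$ to the state $q$ with empty stack. By determinism, $[p\alpha\alpha' q]=\sum_r[p\alpha r][r\alpha' q]$, and for stable $pX$ we have
\begin{equation}\label{eq:rules}
 [pXq]=\sum_{pX\trans{a}r\alpha}a\,[r\alpha q].
\end{equation}

\section{Results}\label{sec:results}

The first theorem is our main result, and the second lists its algorithmic consequences.

\begin{theorem}\label{thm:main}
Given DPDA accepting languages $L_1,\dots,L_k$, one can compute in primitive recursive time a number $B$ with the following property. For every field $\K$ and all $\kappa_1,\dots,\kappa_k\in\K$, if the series
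\[
 \kappa_1\chi_{L_1}+\dots+\kappa_k\chi_{L_k}
\]
vanishes on all words of length at most $B$, then it is zero.
\end{theorem}

\begin{theorem}\label{thm:decide}
The following problems are decidable in primitive recursive time:
\begin{enumerate}[(i)]
 \item\label{it:equiv} language equivalence of unambiguous PDA with bounded nondeterminism;
 \item\label{it:mult} multiplicity equivalence of PDA with bounded nondeterminism;
 \item\label{it:part} given DPDA for $L_0,\dots,L_k$, whether $L_1,\dots,L_k$ are pairwise disjoint and have union $L_0$;
 \item\label{it:xor} given DPDA for $L_1,\dots,L_k$, whether the symmetric difference $L_1\triangle\cdots\triangle L_k$ is empty.
\end{enumerate}
\end{theorem}

Linearity cannot be dropped from Theorem~\ref{thm:main}. The pointwise product of $\chi_{L_1}$ and $\chi_{L_2}$ is zero exactly when $L_1\cap L_2=\emptyset$, and this is undecidable~\cite{GG66}. By complementation, so is $L_1\cup L_2=\Sigma^*$. Hence item~\eqref{it:equiv} fails without unambiguity, already for PDA that guess once. For the same reason, each of the two conditions in item~\eqref{it:part} is undecidable on its own, although their conjunction is decidable.

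\paragraph*{Organization}
Section~\ref{sec:linear} contains the proof of Theorem~\ref{thm:main}. Its two main steps are Proposition~\ref{prop:wide}, which holds for all context-free grammars, and Proposition~\ref{prop:explain}, which uses determinism. Theorem~\ref{thm:decide} is derived in Section~\ref{sec:equiv}.

\section{Testing for Linear Identities}\label{sec:linear}

By Lemma~\ref{lem:normal} we may append an end marker and take disjoint unions of the automata and of the grammars. Thus we fix one normal DPDA in which $L_i$ is accepted by empty stack from $p_i\alpha_i$. We also fix one grammar in Chomsky normal form, with nonterminals $V$, in which each $L_i$ is generated unambiguously by some nonterminal. Let
\[
 f=\kappa_1\chi_{L_1}+\dots+\kappa_k\chi_{L_k}\neq0,\qquad N=\ord f.
\]
Our task is to bound $N$. All the bounds below are primitive recursive in their displayed arguments and in $|\Sigma|$, $|Q|$, $|\Gamma|$ and $|V|$. None depends on $\K$ or on the $\kappa_i$.

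Every word $u$ satisfies $\ord(u^{-1}f)\geq N-|u|$. We call $u$ \emph{tight} if equality holds, that is, if $u$ is a prefix of a shortest word on which $f$ is nonzero. Tight words are closed under prefixes, and each tight word shorter than $N$ has a tight extension by one letter. For $|u|\leq N$, let $f_u$ be the part of $u^{-1}f$ consisting of the words of length exactly $N-|u|$. It is nonzero exactly when $u$ is tight.

The plan is as follows. We first show that after any tight word $u$, the polynomials $f_{uz}$ soon span a space of large dimension. We then show, by induction on $j$, that $j$ deterministic runs cannot reproduce these polynomials for long. In the inductive step, $j-1$ runs do not suffice, so we can eliminate any $j-1$ of the runs and still read the number $N-|u|$ from the remaining one. This number decreases with every letter, which prevents the stack of that run from growing. So all $j$ runs essentially only pop. We can then find a place where they pass through few configurations, and this contradicts the large dimension.

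\subsection{Shortest counterexamples are wide}

The goal of this subsection is the following statement.

\begin{proposition}\label{prop:wide}
For every $W\geq 1$ one can compute $\beta(W)$ such that the following holds. If $u$ is tight and $|u|+\beta(W)<N$, then for some $s\leq\beta(W)$ the polynomials $f_{uz}$ with $|z|=s$ span a $\K$-space of dimension greater than $W$.
\end{proposition}

We begin by showing that long factors of shortest counterexamples cancel under every periodic weighting of the letters. Fix a period $b\geq1$ and commuting indeterminates $\xi_{i,a}$, for $i\in\Z/b\Z$ and $a\in\Sigma$. Put $\xi(a_1\cdots a_\ell)=\xi_{1,a_1}\cdots\xi_{\ell,a_\ell}$.

\begin{lemma}\label{lem:window}
For every $b$ one can compute $\theta(b)$ such that, whenever $\ell>\theta(b)$, $v\neq\eps$ and $|u|+\ell+|v|=N$, we have
\[
 \sum_{|z|=\ell}f[uzv]\,\xi(z)=0.
\]
\end{lemma}
\begin{proof}
We collect all these sums into one power series $G$ in a variable $t$ that records $\ell$. We then show that a nonzero multiple of $G$ is a polynomial of bounded degree in some algebraic functions of $t$.

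Let $\K'$ be the field of rational functions in the $\xi_{i,a}$ over $\K$. Let $\E$ be the valued skew field that Proposition~\ref{prop:mn} gives for $\K'$ and $\Sigma^*\times\Sigma^*$. We work with power series $P=\sum_\ell P_\ell t^\ell$ over $\E$, where $t$ is central and the valuations $\nu(P_\ell)$ are bounded from below. For $P\neq0$ let
\[
 \wt(P)=\min_\ell\,(\nu(P_\ell)+\ell),
\]
and let $\last(P)$ be the largest $\ell$ attaining the minimum. Both quantities are additive on products. Indeed, all terms $P_iP'_j$ satisfy $\nu(P_iP'_j)+i+j\geq\wt(P)+\wt(P')$, and among those with $i+j\geq\last(P)+\last(P')$ equality holds only for $i=\last(P)$ and $j=\last(P')$. We set $\wt(0)=\infty$ and extend $\wt$ to matrices by taking the minimum.

\smallskip\noindent\emph{A linear system.}
For $z=a_1\cdots a_\ell$ let $m_i(z)=t^\ell\xi_{i+1,a_1}\cdots\xi_{i+\ell,a_\ell}$, and let $\tilde v$ be the reversal of $v$. For $g\in\K\langle\!\langle\Sigma^*\rangle\!\rangle$ and $i,j\in\Z/b\Z$ define
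\begin{align*}
 g^{\sL}&=\sum_u g[u]\,(u,\eps), &
 g^{\sL j}&=\sum_{u,\ z\neq\eps,\ |z|\equiv j} g[uz]\,(u,\eps)\,m_0(z),\\
 g^{\sR}&=\sum_v g[v]\,(\eps,\tilde v), &
 g^{i\sR}&=\sum_{z,\ v\neq\eps} g[zv]\,(\eps,\tilde v)\,m_i(z),\\
 g^{ij}&=\sum_{i+|z|\equiv j} g[z]\,m_i(z), &
 g^{\sL\sR}&=\sum_{u,\ z\neq\eps,\ v\neq\eps} g[uzv]\,(u,\tilde v)\,m_0(z).
\end{align*}
The series $g^{ij}$ lie in $\K'[[t]]$, so they are central. Distinguishing where a word is split between two factors, and summing over $l\in\Z/b\Z$, we get
\begin{align}
 (gh)^{ij}&=\textstyle\sum_l g^{il}h^{lj},\label{eq:p1}\\
 (gh)^{i\sR}&=\textstyle\sum_l g^{il}h^{l\sR}+h^{\sR}g^{i\sR},\label{eq:p2}\\
 (gh)^{\sL j}&=\textstyle g^{\sL}h^{\sL j}+\sum_l h^{lj}g^{\sL l},\label{eq:p3}\\
 (gh)^{\sL\sR}&=\textstyle g^{\sL}h^{\sL\sR}+\sum_l g^{\sL l}h^{l\sR}+h^{\sR}g^{\sL\sR}.\label{eq:p4}
\end{align}

For $A\in V$ let $Y_A$ be the series counting the derivation trees of $A$. It has no constant term, and
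\begin{equation}\label{eq:grammar}
 Y_A=\sum_{A\to a}a+\sum_{A\to BC}Y_BY_C.
\end{equation}
There are $r=|V|b^2$ series $Y_A^{ij}$, each divisible by $t$. Let $R_d\subseteq\K'[[t]]$ be the $\K'$-space of polynomials of degree at most $d$ in $t$ and these series. Let $\E R_d$ be its span over $\E$.

Let $x$ be the column vector with three blocks of entries: all $Y_A^{i\sR}$, all products $Y_A^{\sL j}Y_{A'}^{i\sR}$, and all $Y_A^{\sL\sR}$. Let $n$ be its length. Apply \eqref{eq:p2}, \eqref{eq:p3} and \eqref{eq:p4} to \eqref{eq:grammar}, and in the case of \eqref{eq:p3} multiply the result on the right by $Y_{A'}^{i\sR}$. For a letter $a$ we have $a^{i\sR}=(\eps,a)$, $a^{\sL j}\in\K' t$ and $a^{\sL\sR}=0$. We therefore obtain a system
\[
 x=Mx+c,
\]
where $c$ has entries in $\E$ and $M$ has entries in $\E R_1$. Moreover $M=M_0+M_1$, where $\wt(M_1)\geq1$ and $M_0$ comes from the middle sum of \eqref{eq:p4}. The entries of $M_0$ lie in $\K$, and they are nonzero only in rows of the third block and columns of the second. Thus $M_0^2=0$, and so $\wt(M^2)\geq1$. Finally, $G=f^{\sL\sR}$ equals $\rho x$ for a row vector $\rho$ over $\K$.

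\smallskip\noindent\emph{Orders in $R_d$.}
Every nonzero element of $R_d$ vanishes at $t=0$ to order at most $d2^r$. To see this, note that by \eqref{eq:p1} and \eqref{eq:grammar} the tuple $(t,(Y_A^{ij}))$ satisfies $r$ equations of degree at most two in $r+1$ variables. Their Jacobian with respect to the last $r$ variables is the identity at the origin. Hence, over the algebraic closure of $\K'$, the origin lies on a unique component of their zero set. This component is a curve, smooth at the origin with local parameter $t$, and our tuple parametrizes it there. By B\'ezout's inequality~\cite{Hei83} the curve has degree at most $2^r$. A polynomial of degree at most $d$ that does not vanish on the curve thus has at most $d2^r$ zeros on it, counted with multiplicity.

Put $h(d)=\dim R_d\leq(d+1)^{r+1}$. Choose a basis $\varphi_1,\dots,\varphi_{h(d)}$ of $R_d$ in reduced echelon form: $\varphi_i$ has order $o_i\leq d2^r$, and the coefficient of $t^{o_i}$ is $1$ in $\varphi_i$ and $0$ in the other basis elements. If $P=\sum_i e_i\varphi_i$ with $e_i\in\E$, then $P_{o_i}=e_i$, and $\nu(P_\ell)\geq\min_i\nu(e_i)$ for every $\ell$. It follows that $\E R_d$ has dimension $h(d)$ as a left $\E$-space, and that
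\begin{equation}\label{eq:last}
 \last(P)\leq d2^r\qquad\text{for every nonzero }P\in\E R_d.
\end{equation}

\smallskip\noindent\emph{Clearing denominators.}
Let $d_0$ be the least number with $(1+1/n)^{d_0}>(d_0+1)^{r+1}$. Since $h(0)=1$, some $d<d_0$ satisfies $n\,h(d+1)<(n+1)\,h(d)$. Consider the left $\E$-linear map
\[
 \E R_d\times(\E R_d)^n\to(\E R_{d+1})^n,\qquad (P,y)\mapsto P\rho-y(I-M),
\]
where $y$ is a row vector. By comparing dimensions, its kernel contains a nonzero pair $(P,y)$. If $P=0$, then $y=yM^2$, and $\wt(M^2)\geq1$ forces $y=0$. Hence $P\neq0$, and
\[
 PG=P\rho x=y(I-M)x=yc\in\E R_d.
\]
If $G\neq0$, then \eqref{eq:last} gives $\last(G)\leq\last(PG)\leq d_02^r$.

Set $\theta(b)=d_02^r$. The sum in the statement is the coefficient of $(u,\tilde v)$ in $G_\ell$. As $f$ has order $N$, we have $\nu(G_{\ell'})+\ell'\geq N$ for all $\ell'$. If the sum were nonzero, then equality would hold for $\ell'=\ell$, and so $\ell\leq\last(G)\leq\theta(b)$.
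\qed\end{proof}

\begin{proof}[of Proposition~\ref{prop:wide}]
Put $m_{W+1}=1$ and $m_r=m_{r+1}+\theta(m_{r+1}+1)$ for $r=W,\dots,1$. Let $\beta(W)=m_1$. For $s\leq m_1$ let $U_s$ be the span of the $f_{uz}$ with $|z|=s$, and suppose that all these spaces have dimension at most $W$.

Since $a^{-1}f_{uz}=f_{uza}$, the quotient by a letter $a$ maps $U_{s-1}$ to $U_s$. Fix bases, and let $P_{s,a}$ be the matrix of this map acting on row vectors. Let $P_s=\sum_a\zeta_{s,a}P_{s,a}$, where the $\zeta_{s,a}$ are distinct commuting indeterminates. The \emph{rank of an interval} in $\{1,\dots,m_1\}$ is the rank of the product of the $P_s$ over it. It is at most $W$. It is also at least $1$, because $u$ has a tight extension by $m_1$ letters and different words give different monomials.

Let $r\leq W+1$ be the largest number such that some interval $J$ of length $m_r$ has rank at least $r$. Then $1\leq r\leq W$. Put $m=m_{r+1}$ and $b=m+1$. All subintervals of $J$ have rank at least $r$, and by maximality those of length $m$ have rank exactly $r$.

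Now substitute $\xi_{i,a}$, with $i$ taken modulo $b$, for the indeterminates of the $i$-th matrix of $J$. On a subinterval of length at most $b$ this is a renaming, so its rank does not change. We claim that every initial segment of $J$ of length at least $m$ still has rank at least $r$. This follows by induction from Frobenius' inequality
\[
 \rk(XYZ)\geq\rk(XY)+\rk(YZ)-\rk(Y),
\]
where $XY$ is the product over the current segment, $Y$ is the product of its last $m$ matrices, and $Z$ is the next matrix.

In particular the product over $J$ is still nonzero. This product is the matrix of the map $g\mapsto\sum_{|z|=m_r}\xi(z)\,z^{-1}g$ on one of the spaces $U_s$. So this map is nonzero on some $f_{u'}$, and there is a word $v$ with $|u'|+m_r+|v|=N$ and $\sum_{|z|=m_r}f[u'zv]\,\xi(z)\neq0$. We have $v\neq\eps$ because $|u|+m_1<N$. As $m_r>\theta(b)$, this contradicts Lemma~\ref{lem:window}.
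\qed\end{proof}

\subsection{Two lemmas on valued skew fields}

The first lemma is Gaussian elimination with pivots of least valuation.

\begin{lemma}\label{lem:proj}
Let $\F$ be a valued skew field and $E$ a subspace of $\F^n$. There is an integral $n\times n$ matrix $\Pi_E$ that vanishes on $E$ and satisfies $y-\Pi_Ey\in E$ for all $y\in\F^n$.
\end{lemma}
\begin{proof}
We build integral vectors $e_1,\dots,e_r\in E$ and coordinates $z_1,\dots,z_r$ such that $e_i[z_i]=1$ and $e_i[z_j]=0$ for $j\neq i$. If the vectors built so far do not span $E$, take a nonzero vector of $E$ that vanishes at $z_1,\dots,z_r$. Let $z_{r+1}$ be a coordinate where it has least valuation, and divide it on the right by that entry to get $e_{r+1}$. Then replace each earlier $e_i$ by $e_i-e_{r+1}e_i[z_{r+1}]$. Once the vectors span $E$, put $\Pi_Ey=y-\sum_ie_i\,y[z_i]$.
\qed\end{proof}

The second lemma is our version of the extension theorem~\cite{Sti02,Sen03,Jan14}, and it follows the same plan of removing one unknown at a time along a recurring pattern. Its bound does not depend on the entries of the matrices. We need this because we have no control over the coefficients that elimination produces. Let $Z(0,r)=1$ and $Z(n+1,r)=Z(n,r)\cdot(r^{Z(n,r)}+1)$.

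\begin{lemma}\label{lem:zimin}
Let $\F$ be a valued skew field. For $0\leq i<\ell$, let $s_i\in\F^{1\times n}$, let $\sigma_i\in\F^{n\times n}$ be integral, and let $y_i\in\F^n$, with $y_{i+1}=\sigma_iy_i$ for $i<\ell-1$. Suppose that the pairs $(s_i,\sigma_i)$ take at most $r$ values, and that the valuations $\nu(s_iy_i)$ are finite and strictly decreasing. Then $\ell<Z(n,r)$.
\end{lemma}
\begin{proof}
Every word of length $Z(n,r)$ over $r$ letters has a factor $w_n$, where $w_0$ is a letter and $w_l=w_{l-1}v_lw_{l-1}$ for some words $v_l$. This follows by induction, since among $r^{Z(n,r)}+1$ consecutive blocks of length $Z(n,r)$ two are equal.

Suppose that $\ell\geq Z(n,r)$, and apply this to the word of pairs $(s_i,\sigma_i)$. For $i\geq1$ let $l(i)$ be one plus the exponent of $2$ in $i$. Consider the vectors at the $2^n$ occurrences of $w_0$ given by the definition of $w_n$, and let $P_l$ be the product of the matrices along $w_0v_l$. We obtain vectors $x_0,\dots,x_{2^n-1}\in\F^n$, integral matrices $P_1,\dots,P_n$ and a row $s$ such that
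\begin{equation}\label{eq:ruler}
 x_i=P_{l(i)}x_{i-1},\qquad \infty>\nu(sx_0)>\nu(sx_1)>\dots>\nu(sx_{2^n-1}).
\end{equation}
We show by induction on $n$ that this is impossible. For $n=0$ we have $sx_0=0$.

Let $n\geq1$. Multiplying $s$ on the left by a nonzero scalar shifts all the valuations equally. So, after permuting coordinates, we may assume that $s=(s',1)$ with $s'$ integral. Let $\pi\colon\F^n\to\F^{n-1}$ delete the last coordinate, and let $\iota(y)=(y,-s'y)$. Both maps are integral, and $x-\iota\pi x=(0,\dots,0,sx)$. Put $\delta_i=\nu(sx_i)$ and $P'_l=\pi P_l\iota$. Define $x'_0=\pi x_0$ and $x'_i=P'_{l(i)}x'_{i-1}$. We claim that
\[
 \nu(x_i-\iota x'_i)\geq\delta_i\quad(i\geq0),\qquad
 \nu(sP_{l(i)}\iota x'_{i-1})=\delta_i\quad(i\geq1).
\]
The first statement is clear for $i=0$. If it holds for $i-1$, then the vector
\[
 e=x_i-P_{l(i)}\iota x'_{i-1}=P_{l(i)}(x_{i-1}-\iota x'_{i-1})
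\]
has $\nu(e)\geq\delta_{i-1}>\delta_i$. Applying $s$ gives the second statement for $i$. The first follows from $x_i-\iota x'_i=(x_i-\iota\pi x_i)+\iota\pi e$.

Now $l(2i+1)=1$ and $l(2i)=l(i)+1$. Hence the vectors $x'_0,x'_2,x'_4,\dots$, the matrices $P'_{l+1}P'_1$ for $1\leq l<n$, and the row $sP_1\iota$ satisfy \eqref{eq:ruler} for $n-1$, with valuations $\delta_1>\delta_3>\cdots$. This contradicts the induction hypothesis.
\qed\end{proof}

\subsection{Explanations}

From now on, $\F$ is the valued skew field containing $\K\langle\!\langle\Sigma^*\rangle\!\rangle$ given by Proposition~\ref{prop:mn}. To eliminate a run, we need to replace the deep part of a stack by arbitrary elements of $\F$. We extend the notion of configuration accordingly.

A \emph{cell} is a pair $C=(X,\phi)$, where $X\in\Gamma$ and $\phi$ is a partial function from $Q$ to $\F$. If $\phi$ is nowhere defined, the cell is \emph{plain} and we identify it with $X$. A \emph{stack} is a nonempty sequence of cells whose bottom cell has a total function $\phi$. For a state $p$ and a stack $C\gamma$ with $C=(X,\phi)$, we call $pC\gamma$ \emph{frozen} if $\phi(p)$ is defined. Otherwise we call it \emph{stable} or \emph{unstable} according to the pair $pX$. Its \emph{height} is the number of cells, and its \emph{value} is
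\[
 \val(pC\gamma)=
 \begin{cases}
  \phi(p)&\text{if $pC\gamma$ is frozen,}\\
  \sum_q[pXq]\val(q\gamma)&\text{otherwise.}
 \end{cases}
\]
Let $\stab{p\gamma}$ be the result of applying $\eps$-rules to $p\gamma$ until it is frozen or stable. This does not change the value.

A \emph{configuration} is a frozen or stable $p\gamma$, or the dead configuration $\bot$, which has value $0$. If $c=pC\gamma$ is stable, with $C=(X,\phi)$, and there is a rule $pX\trans{a}q\alpha$, then $c\cdot a=\stab{q\alpha\gamma}$. In all other cases $c\cdot a=\bot$. This notation extends to words.

We say that configurations $c_1,\dots,c_j$ \emph{explain} a word $u$ \emph{up to depth} $D$ if
\[
 \nu\Big((uz)^{-1}f-\sum_{i=1}^j\val(c_i\cdot z)\Big)>N-|uz|
 \qquad\text{for all }z\in\Sigma^{\leq D}.
\]

\begin{proposition}\label{prop:explain}
For every $j\geq0$ one can compute $D_j\geq1$ such that no tight word $u$ with $|u|+D_j<N$ is explained up to depth $D_j$ by $j$ configurations.
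\end{proposition}

\begin{proof}[of Theorem~\ref{thm:main} from Proposition~\ref{prop:explain}]
Let $C_i$ be a cell whose function is constantly $\kappa_i$, and let $c_i=\stab{p_i\alpha_iC_i}$. Then $\val(c_i)=\kappa_i\chi_{L_i}$. If the cells of a configuration $c$ carry only elements of $\K$, then $\val(c\cdot a)=a^{-1}\val(c)$. This follows from \eqref{eq:rules} if $c$ is stable, and otherwise both sides are zero. Hence $\sum_i\val(c_i\cdot z)=z^{-1}f$ for all $z$. So $c_1,\dots,c_k$ explain the tight word $\eps$ up to every depth, and therefore $N\leq D_k$.
\qed\end{proof}

Before proving the proposition, we describe what a configuration can do in $D\geq1$ steps. Fix $\varpi\in\F$ with $\nu(\varpi)=1$, for instance a letter. The \emph{observation} of $c$ is the column vector
\[
 \obs(c)=\big(\varpi^{|z|}\val(c\cdot z)\big)_{z\in\Sigma^{\leq D}}.
\]
Because of $\eps$-rules, it may involve cells arbitrarily deep in the stack. We therefore view a configuration as a term with shared subterms, as in~\cite{Jan10}. For $c\neq\bot$ and $q\in Q$, let $c/q=\stab{q\gamma}$ if $c=pC\gamma$ is stable, and $c/q=c$ if $c$ is frozen. Extend this to $c/\pi$ for \emph{addresses} $\pi\in Q^*$.

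The \emph{nodes} of $c$ are the configurations $c/\pi$ with $|\pi|\leq D$. A node is \emph{inner} if it is stable and has an address shorter than $D$. The other nodes are \emph{leaves}, and we list them in the order of their first addresses. The \emph{type} of $c$ records which addresses in $Q^{\leq D}$ give the same node, which give frozen nodes, and the top pair $pX$ of each stable node. The configuration $\bot$ has a type of its own and no leaves. With $n=|Q^{\leq D}|$, the number of types is at most
\[
 T=1+(|Q||\Gamma|+1)^n\,2^{n^2}.
\]

\begin{lemma}\label{lem:types}
For every type $\tau$ there is a matrix $M_\tau$ over $\F$ such that:
\begin{enumerate}[(i)]
 \item\label{it:obs} if $c$ has type $\tau$ and $y$ is the vector of values of its leaves, then $\obs(c)=M_\tau y$;
 \item\label{it:realize} every vector in the column space $E_\tau$ of $M_\tau$ is the observation of some configuration.
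\end{enumerate}
\end{lemma}
\begin{proof}
The case of $\bot$ is trivial, so let $c\neq\bot$ have type $\tau$. By induction on $|z|\leq D$, the configuration $c\cdot z$ has one of three forms:
\begin{itemize}
 \item $\bot$;
 \item a node $c/\pi$ with $|\pi|\leq|z|$;
 \item $q\alpha\gamma$, where $\alpha$ is a nonempty word of plain cells and $pC\gamma=c/\pi$ is an inner node with $|\pi|<|z|$.
\end{itemize}
Indeed, a step from an inner node $c/\pi$, or from the third form, either dies, or leaves some plain cells above $\gamma$, or removes them all and ends in $\stab{q'\gamma}=c/\pi q'$. The form of $c\cdot z$ and the data $\pi,q,\alpha$ depend only on $z$ and $\tau$.

In the third form, the value is $\sum_{q'}[q\alpha q']\val(c/\pi q')$. The value of an inner node $c/\pi$ with top pair $pX$ and $|\pi|<D$ is $\sum_{q'}[pXq']\val(c/\pi q')$, and the nodes $c/\pi q'$ have smaller height. Expanding inner nodes repeatedly, we write $\val(c\cdot z)$ as a left linear combination of values of leaves, with coefficients depending only on $z$ and $\tau$. This defines $M_\tau$ and proves~\eqref{it:obs}.

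For~\eqref{it:realize}, take any vector $y$ indexed by the leaves. Each leaf is $q\gamma'$ for a suffix $\gamma'$ of the stack of $c$, and different leaves differ in $q$ or in $\gamma'$. For each leaf $q\gamma'$, set $\phi(q)$ in the top cell of $\gamma'$ to the corresponding entry of $y$. Call the resulting configuration $c'$. Leaves were already frozen or stable, so no sequence of $\eps$-rules is affected. Inner nodes stay stable, and leaves with an address shorter than $D$ were already frozen. Hence the computation above applies unchanged to $c'$ and gives $\obs(c')=M_\tau y$.
\qed\end{proof}

\subsection{Isolating one run}

We now prove Proposition~\ref{prop:explain} by induction on $j$. We can take $D_0=1$, since a tight word $u$ has $\nu(u^{-1}f)=N-|u|$.

Let $j\geq1$, and use $D=D_{j-1}$ in the definitions of observations and types. We will put $D_j=D+R$. The number $R$ is chosen at the end of Section~\ref{sec:cones}, in terms of constants that do not depend on it. Suppose, towards a contradiction, that $u$ is tight, that $|u|+D+R<N$, and that $c_1,\dots,c_j$ explain $u$ up to depth $D+R$. Let
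\[
 \T=\{x\in\Sigma^{\leq R}\mid ux\text{ is tight}\}.
\]
This is a tree in which every word shorter than $R$ has a child. Put $S=T^{j-1}|\Sigma^{\leq D}|$. The next lemma is the only place where the induction hypothesis is used.

\begin{lemma}\label{lem:isolate}
There is a set $\Lambda$ of at most $S$ row vectors over $\F$ such that, for every $i\leq j$ and every $x\in\T$, some $\lambda\in\Lambda$ satisfies
\[
 \nu\big(\lambda\obs(c_i\cdot x)\big)=N-|ux|.
\]
\end{lemma}
\begin{proof}
For every space $E$ that is a sum of $j-1$ spaces $E_\tau$, fix a matrix $\Pi_E$ as in Lemma~\ref{lem:proj}. Let $\Lambda$ consist of the rows of these matrices.

Fix $i$ and $x$. Put $\ell=N-|ux|$ and $y=(\varpi^{|z|}(uxz)^{-1}f)_{z\in\Sigma^{\leq D}}$, so that $\nu(y)=\ell$. A list of configurations explains $ux$ up to depth $D$ exactly when the sum of their observations differs from $y$ by a vector of valuation greater than $\ell$. In particular,
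\begin{equation}\label{eq:approx}
 \nu\Big(y-\sum_{i'=1}^j\obs(c_{i'}\cdot x)\Big)>\ell.
\end{equation}

Let $E$ be the sum of the spaces $E_\tau$ for the types of the configurations $c_{i'}\cdot x$ with $i'\neq i$. As $\Pi_E$ is integral, $\nu(\Pi_Ey)\geq\ell$. The vector $y-\Pi_Ey$ lies in $E$, so by Lemma~\ref{lem:types}\eqref{it:realize} it is a sum of $j-1$ observations. If we had $\nu(\Pi_Ey)>\ell$, then $j-1$ configurations would explain the tight word $ux$ up to depth $D_{j-1}$. Since $|ux|+D_{j-1}<N$, the induction hypothesis excludes this. Hence $\nu(\Pi_Ey)=\ell$.

By Lemma~\ref{lem:types}\eqref{it:obs}, $\Pi_E$ vanishes on $\obs(c_{i'}\cdot x)$ for all $i'\neq i$. Applying $\Pi_E$ to \eqref{eq:approx} thus gives $\nu(\Pi_E\obs(c_i\cdot x))=\ell$, and some row of $\Pi_E$ attains this valuation.
\qed\end{proof}

Let $H=Z(n,ST|\Gamma|)$, where $n=|Q^{\leq D}|$ as before.

\begin{corollary}\label{cor:run}
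For every $i\leq j$ the following hold.
\begin{enumerate}[(i)]
 \item\label{it:visits} No $x\in\T$ has $c_i\cdot x=\bot$. For each configuration $c$, the words $x\in\T$ with $c_i\cdot x=c$ have at most $S$ different lengths.
 \item\label{it:climb} If $xx'\in\T$, then the height of $c_i\cdot xx'$ is less than the height of $c_i\cdot x$ plus~$H$.
\end{enumerate}
\end{corollary}
\begin{proof}
Item~\eqref{it:visits} holds because $\obs(\bot)=0$, and because in Lemma~\ref{lem:isolate} the configuration and $\lambda$ determine $|x|$.

For~\eqref{it:climb}, let $h_0$ be the height of $c_i\cdot x$, and suppose that $c_i\cdot xx'$ has height at least $h_0+H$. A step increases the height by at most one. So for each $h$ with $h_0\leq h<h_0+H$ there is a longest word $x_h$, between $x$ and $xx'$ in the prefix order, such that $c_i\cdot x_h$ has height $h$, and all later heights on this path exceed $h$. The lengths $|x_h|$ strictly increase with $h$.

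The configuration $c_i\cdot x_h$ is stable. Let $\gamma_h$ be its stack without the top cell. The next step replaces the top cell by two plain cells. The lower one, which we call $X_h$, is not touched again on this path. Hence $\gamma_{h+1}=X_h\gamma_h$.

For a stack $\gamma$, let $y(\gamma)$ be the vector of the values $\val(\stab{q\gamma}/\pi)$, indexed by the nonempty addresses $q\pi\in Q^{\leq D}$. Pad it with a zero to have dimension $n$. For $X\in\Gamma$ we have $y(X\gamma)=\sigma_X\,y(\gamma)$, with an integral matrix $\sigma_X$ that depends only on $X$. Indeed, if $qX\trans{\eps}q'$, then $\stab{qX\gamma}=\stab{q'\gamma}$. If $qX$ is stable, then $\val(qX\gamma)=\sum_{q'}[qXq']\val(\stab{q'\gamma})$ and $(qX\gamma)/q'\pi=\stab{q'\gamma}/\pi$.

The values of the leaves of $c_i\cdot x_h$ are entries of $y(\gamma_h)$. By Lemmas~\ref{lem:types}\eqref{it:obs} and~\ref{lem:isolate}, there is a row $s_h$, determined by a type and an element of $\Lambda$, such that
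\[
 \nu\big(s_h\,y(\gamma_h)\big)=N-|ux_h|.
\]
These $H$ valuations are finite and strictly decreasing, and the pairs $(s_h,\sigma_{X_h})$ take at most $ST|\Gamma|$ values. This contradicts Lemma~\ref{lem:zimin}.
\qed\end{proof}

\subsection{Finding a narrow cone}\label{sec:cones}

By Corollary~\ref{cor:run}, along $\T$ each run essentially only pops its initial stack. This does not yet bound the number of configurations reached by words of a given length, because different words may pop at different speeds. We obtain such a bound by passing to a suitable part of $\T$.

The \emph{floor} $\fl_i(x)$ of $x\in\T$ is the least height of $c_i\cdot x'$ over all prefixes $x'$ of $x$. If $\fl_i(x)=h$, then the stack of $c_i\cdot x$ consists of the bottom $h-1$ cells of $c_i$ and at most $H$ further cells. Each of the latter is plain or is the original cell at height $h$. By Corollary~\ref{cor:run}\eqref{it:visits}, the words with a given floor therefore have at most
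\[
 e_0=S\,|Q|\,(|\Gamma|+2)^H
\]
different lengths. In particular, the floor drops within any $e_0$ consecutive steps in~$\T$.

A word $xa\in\T$ is a \emph{crossing of $h$} for run $i$ if $\fl_i(x)>h\geq\fl_i(xa)$. In that case $c_i\cdot xa=\stab{q\gamma}$ for some state $q$, where $\gamma$ consists of the bottom $h$ cells of $c_i$. So the crossings of $h$ lead to at most $|Q|$ configurations, and they have at most $|Q|S$ different lengths.

For $x\in\T$ with $|x|+e\leq R$, the \emph{cone} of depth $e$ with root $x$ is
\[
 \Cone(x,e)=\{xz\in\T\mid |z|\leq e\}.
\]
We say that $h$ is crossed \emph{inside} a cone if some word of the cone other than its root is a crossing of $h$. Let $\crs_i(x,e)$ be the maximum, over all $h$, of the number of different lengths of such crossings for run $i$. Let $\crs(x,e)=\sum_i\crs_i(x,e)$. No $\crs_i$ increases when we pass to a subcone. We always have $\crs(x,e)\leq j|Q|S$, and $\crs_i(x,e)\geq1$ if $e\geq e_0$.

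\begin{lemma}\label{lem:cones}
Let $e\geq e_0$, let $W=j|Q|(|\Sigma|+1)^e$, and let $\ell=\beta(W)$. Every cone $\Cone(x,\ell+e)$ contains a cone $\Cone(y,e)$ with $\crs(y,e)<\crs(x,\ell+e)$.
\end{lemma}
\begin{proof}
We first claim that there are a run $i$ and words $y,y'\in\Cone(x,\ell)$ with
\begin{equation}\label{eq:inversion}
 |y'|>|y|+e\qquad\text{and}\qquad\fl_i(y')\geq\fl_i(y).
\end{equation}
Suppose not, and fix $i$ and $s\leq\ell$. We show that the words $xz\in\T$ with $|z|=s$ lead run $i$ to at most $|Q|(|\Sigma|+1)^e$ configurations. This is clear if $s\leq e$. Otherwise, let $h+1$ be the least floor of a word $xz'\in\T$ with $|z'|=s-e-1$. Since \eqref{eq:inversion} fails, every $xz\in\T$ with $|z|=s$ has floor at most $h$, while its prefix that is $e+1$ letters shorter has floor above $h$. So $xz$ is a crossing of $h$ followed by at most $e$ letters, which gives the bound.

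For $xz\in\T$, the definition of an explanation shows that $f_{uxz}$ equals $\sum_i\val(c_i\cdot xz)$ modulo the $\K$-subspace
\[
 \{g\in\F\mid\nu(g)>N-|ux|-s\}.
\]
For the other words $z$ of length $s$ we have $f_{uxz}=0$. This subspace contains no nonzero homogeneous polynomial of degree $N-|ux|-s$. Hence the $f_{uxz}$ with $|z|=s$ span a space of dimension at most $W$, for every $s\leq\beta(W)$. As $ux$ is tight and $|ux|+\ell<N$, this contradicts Proposition~\ref{prop:wide} and proves the claim.

Take $i$, $y$ and $y'$ as in \eqref{eq:inversion}, and consider only run $i$. Let $m$ and $m'$ be the least floors in $\Cone(y,e)$ and $\Cone(y',e)$, respectively. Both cones lie in $\Cone(x,\ell+e)$, and all words of the first are shorter than $y'$.

Suppose that $m'\leq m$. Every $h$ crossed inside $\Cone(y,e)$ satisfies
\[
 m'\leq m\leq h<\fl_i(y)\leq\fl_i(y').
\]
So $h$ is also crossed inside $\Cone(y',e)$, by a word longer than all words of $\Cone(y,e)$. Hence $\crs_i(y,e)<\crs_i(x,\ell+e)$.

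Suppose now that $m<m'$. Every $h$ crossed inside $\Cone(y',e)$ satisfies
\[
 m<h<\fl_i(y')\leq\fl_i(x).
\]
So $h$ is also crossed after $x$ on the path to a word of floor $m$ in $\Cone(y,e)$, by a word shorter than $y'$. Hence $\crs_i(y',e)<\crs_i(x,\ell+e)$.

In either case one summand of $\crs$ decreases and the others do not increase.
\qed\end{proof}

We can now finish the proof of Proposition~\ref{prop:explain}. Starting from $e_0$, define
\[
 e_{r+1}=e_r+\beta\big(j|Q|(|\Sigma|+1)^{e_r}\big),
 \qquad R=e_{j|Q|S+1}.
\]
By Lemma~\ref{lem:cones} and induction on $r$, every cone $\Cone(x,e_r)$ has $\crs(x,e_r)\geq r$. For $\T=\Cone(\eps,R)$ this contradicts $\crs(\eps,R)\leq j|Q|S$. So $D_j=D_{j-1}+R$ has the required property. The numbers $T$, $S$, $H$, $e_r$ and $R$ are primitive recursive in $j$, $D_{j-1}$ and the sizes of the automaton and the grammar, so $D_j$ is primitive recursive as well. This completes the proofs of Proposition~\ref{prop:explain} and Theorem~\ref{thm:main}.

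\section{Testing for Equivalence}\label{sec:equiv}

To prove Theorem~\ref{thm:decide}, we use the familiar decomposition of a PDA with bounded nondeterminism into DPDA (compare~\cite{Her97}), in a form that preserves runs.

\begin{lemma}\label{lem:decompose}
Given a PDA $\A$ with bounded nondeterminism, one can compute in primitive recursive time DPDA $\A_1,\dots,\A_m$ such that, for every word, the accepting runs of $\A$ are in bijection with the disjoint union of the accepting runs of the $\A_i$. If no $\eps$-transition leaves a final state of $\A$, then the same holds for each $\A_i$.
\end{lemma}
\begin{proof}
The sequences of guesses made by accepting runs form a context-free language. A PDA for it is obtained from $\A$ by letting each guess read its own name and letting all other transitions read $\eps$. This language is finite by assumption, so its words can be listed.

For each such sequence $g_1\cdots g_r$, build an automaton that simulates $\A$ and keeps a number $i\in\{0,\dots,r\}$ in its state, initially $0$. It may use every transition of $\A$ that is not a guess. If $i<r$ it may also use $g_{i+1}$, and it then increments $i$. Its final states are those of $\A$ with $i=r$. No two of its transitions conflict, so it is a DPDA. Its accepting runs correspond to the accepting runs of $\A$ whose sequence of guesses is $g_1\cdots g_r$.
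\qed\end{proof}

\begin{proof}[of Theorem~\ref{thm:decide}]
By Theorem~\ref{thm:main}, a linear identity between deterministic context-free languages, over $\mathbb Q$ or over a finite field, can be decided by checking all words of length at most $B$. Each of the four problems is such an identity.

For~\eqref{it:equiv}, apply Lemma~\ref{lem:decompose} to both automata. If $\A$ is unambiguous, then the languages of the $\A_i$ are pairwise disjoint, so $\chi_{L(\A)}=\sum_i\chi_{L(\A_i)}$ over $\mathbb Q$. For~\eqref{it:mult}, each $\A_i$ has at most one accepting run on any word, so the same sum counts the accepting runs of $\A$. Item~\eqref{it:part} is the identity $\chi_{L_0}=\chi_{L_1}+\dots+\chi_{L_k}$ over $\mathbb Q$. Item~\eqref{it:xor} is the identity $\chi_{L_1}+\dots+\chi_{L_k}=0$ over the field with two elements.
\qed\end{proof}

\section{Discussion}

Equivalence of arbitrary unambiguous PDA remains open. Much of our proof applies to it: Propositions~\ref{prop:wide} and~\ref{prop:explain} use only that $f$ is a linear combination of series counting derivation trees. They show that if two grammars first differ on a very long word, then no long stretch of their shortest counterexamples can be explained by a few deterministic runs. Bounded nondeterminism is needed only to supply such an explanation at the start.

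Two intermediate classes seem worth studying next. The first consists of PDA that may guess arbitrarily often but have a bounded number of runs alive at any time. Our induction does not apply to them, because after one run has been eliminated the others may branch again. The second is the closure of the deterministic context-free languages under unambiguous union, concatenation and star, where the number of runs alive is unbounded.

We have not tried to optimize the complexity. Each summand adds a tower of exponentials to our bound, and we do not know whether the problems of Theorem~\ref{thm:decide} are elementary, or whether they are harder than equivalence of two DPDA.

\end{document}
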